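\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}

\title{Clique-free subgraphs with large\\ fractional chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For $s\ge 3$, let $h_s(k)$ be the largest real number such that every graph with fractional chromatic number at least $k$ has a $K_s$-free subgraph with fractional chromatic number at least $h_s(k)$. We prove, uniformly in $s$, that
\[ h_s(k)=\Omega\Bigl(\frac{k^{1-1/(s-1)}}{\log^3 k}\Bigr)\qquad\mbox{as }k\to\infty. \]
This is best possible up to a factor of order $\log^3 k$. It gives the exponent, for every forbidden clique, in the fractional version of the Erd\H{o}s--Hajnal problem on subgraphs of large chromatic number.
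\end{abstract}

\section{Introduction}

A graph may need many colors without containing a large clique, and by a theorem of Erd\H{o}s~\cite{E59} it need not even contain a short cycle. Erd\H{o}s and Hajnal~\cite{E69} asked whether such examples can be found inside \emph{every} graph of sufficiently large chromatic number. R\"odl~\cite{R} showed that triangle-free examples can, and Steiner~\cite{St} recently improved the bounds in R\"odl's theorem. For subgraphs of larger girth, see Li~\cite{Li} and Nguyen and Walczak~\cite{NW}.

\medskip

Our subject is the quantitative problem for the fractional chromatic number $\chi_f$. For an integer $s\ge3$ and a real $k\ge1$, put
\[ h_s(k)=\inf_{G:\,\chi_f(G)\ge k}\ \max\{\chi_f(H): H\subseteq G\mbox{ and $H$ is $K_s$-free}\}. \]
The \emph{host} $G$ is any finite graph, and $H$ need not be induced. Mohar and Wu~\cite{MW} proved the fractional analogue of R\"odl's theorem, namely that $h_3(k)\to\infty$. The value of $k$ which they need to ensure $h_3(k)\ge x$ is of tower type in $x$. We know of no polynomial lower bound on $h_s(k)$ in the literature for any fixed $s$.

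\medskip

For complete hosts, the problem is essentially that of estimating the Ramsey number $r(s,t)$. The bound $r(s,t)\le t^{s-1}$ of Erd\H{o}s and Szekeres~\cite{ES} implies that a $K_s$-free subgraph of $K_k$ has chromatic number $O(k^{1-1/(s-1)})$. The random construction of Spencer~\cite{Sp} reaches the exponent $1-2/(s+1)$, which is smaller when $s\ge4$. The correct exponent was obtained for $s=4$ by Mattheus and Verstraete~\cite{MV}, and for all $s$ by Brada\v{c}~\cite{Br}, whose theorem supplies $K_s$-free graphs $H\subseteq K_k$ with
\begin{equation}\label{complete}
\chi_f(H)=\Omega_s\Bigl(\bigl(k/\log^2 k\bigr)^{1-1/(s-1)}\Bigr).
\end{equation}
The logarithmic factor has since been sharpened~\cite{OAI,X}.

\medskip

A general host need not contain a large clique, and its order need not be bounded in terms of $k$. Moreover, the vertex weights which certify $\chi_f(G)\ge k$ may range over arbitrarily many scales. We show that none of this changes the exponent:

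\begin{theorem}\label{main}
For every integer $s\ge3$ and every real $k\ge4$,
\[ 2^{-23}\,\frac{k^{1-1/(s-1)}}{\log^3 k}\ \le\ h_s(k)\ \le\ 5\,k^{1-1/(s-1)}. \]
\end{theorem}

Thus complete graphs are the worst hosts, up to logarithmic factors. For complete hosts our logarithmic factor is weaker than that of (\ref{complete}); the content of the theorem is that it holds for all hosts. The proof also shows that every $n$-vertex graph with independence number at most $n/k$ has a spanning $K_s$-free subgraph with independence number $O(nk^{1/(s-1)-1}\log^3 k)$.

\medskip

There is a multicolor version. Define $h_{s_1,\dots,s_b}(k)$ in the same way as $h_s(k)$, but let $H$ range over unions $H_1\cup\dots\cup H_b$ in which each $H_j$ is $K_{s_j}$-free.

\begin{theorem}\label{multi}
Fix $s_1,\dots,s_b\ge3$ and let $S=\sum_{j=1}^b(s_j-2)$. As $k\to\infty$,
\[ \Omega\Bigl(\frac{k^{S/(S+1)}}{\log^4 k}\Bigr)\ \le\ h_{s_1,\dots,s_b}(k)\ \le\ O\bigl(k^{S/(S+1)}\bigr). \]
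\end{theorem}

We label the vertices of the host by random vertices of Brada\v{c}'s digraph~\cite{Br}, and keep those edges which follow its arcs. For a complete host, this amounts to randomly sampling an algebraic clique-free graph. Such samples are analyzed in~\cite{MuV,MV,Br} by counting independent sets with the container method, which originates with Kleitman and Winston~\cite{KW}. For an arbitrary weighted host we replace the count by an entropy argument, in which conditional probabilities serve as containers. Other probabilistic forms of the container method are due to Nenadov~\cite{N} and to Campos and Samotij~\cite{CS}. The idea of ordering the vertices by decreasing weight and working with initial segments is taken from Mohar and Wu~\cite{MW,MW2}.

\subsection{Organization}

Section~\ref{sec:flags} describes Brada\v{c}'s digraph and establishes the property of it that we need. Every large set of its vertices supports a probability measure of one of logarithmically many types, and any two measures of the same type are joined by many arcs.

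\medskip

Section~\ref{sec:random} proves that any digraph with this property can be transferred to any host of sufficiently large fractional chromatic number. This is the main step, and it uses no geometry. Theorems~\ref{main} and~\ref{multi} are deduced in Sections~\ref{sec:main} and~\ref{sec:multi}.

\medskip

Logarithms are natural unless a base is shown, and $\HH$ denotes Shannon entropy. A \emph{measure} on a finite set is a non-negative function $\mu$, and we write $\mu(X)=\sum_{x\in X}\mu(x)$. A \emph{weighting} of a graph $G$ is a probability measure $w$ on $V(G)$, and $\alpha_w(G)$ is the largest weight of an independent set. By linear programming duality,
\begin{equation}\label{dual}
\chi_f(G)=\max_w \frac1{\alpha_w(G)}.
\end{equation}

\section{Flags in projective space}\label{sec:flags}

Let $d\ge2$ and let $q\ge2$ be a power of two. A \emph{flag} of $\mathrm{PG}(d,q)$ is a pair $(x,y)$, where $y$ is a hyperplane and $x$ is a point of $y$. The digraph $D_{d,q}$ has the set $F$ of all flags as its vertex set, and
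\[ (x,y)\to(x',y')\quad\mbox{if and only if}\quad x\in y'\ \mbox{ and }\ x'\notin y. \]
This is the digraph $D^*$ of~\cite{Br}, where this form of the construction is credited to an OpenAI model. For $d=2$ it is close to a construction of Codenotti, Pudl\'ak and Resta~\cite{CPR}.

Let $M$ be the point-hyperplane incidence matrix, let $p$ be the proportion of its entries which equal $1$, and put $E=M-pJ$, where $J$ is the all-ones matrix. The following facts are known, part (iii) being Lemma 2.11 of~\cite{Br}.

\begin{proposition}\label{basic}
With the notation above,
\begin{itemize}
\item[{\rm(i)}] $q^{2d-1}\le|F|\le4q^{2d-1}$ and $1/(q+1)\le p\le 1/q$;
\item[{\rm(ii)}] the operator norm of $E$ is $\lambda=q^{(d-1)/2}$;
\item[{\rm(iii)}] there are no flags $f_1,\dots,f_{d+1}$ with $f_i\to f_j$ for all $i<j$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $n_j=1+q+\dots+q^j$. There are $n_d$ points and $n_d$ hyperplanes, and $M$ has row and column sums $n_{d-1}$. Thus $|F|=n_dn_{d-1}$ and $p=n_{d-1}/(qn_{d-1}+1)$, which gives (i).

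Two distinct points lie in $n_{d-2}$ hyperplanes, so $MM^{T}=q^{d-1}I+n_{d-2}J$. Hence $EE^T$ annihilates constant vectors and is multiplication by $q^{d-1}$ on their orthogonal complement. This gives (ii).

For (iii), suppose that $f_i=(x_i,y_i)$ are such flags. The hyperplane $y_j$ contains $x_1,\dots,x_j$, and for $j\le d$ it does not contain $x_{j+1}$. So $x_1,\dots,x_{d+1}$ span $\mathrm{PG}(d,q)$. But they all lie in $y_{d+1}$, a contradiction.
\end{proof}

\subsection{Mixing digraphs}

For a digraph $D$ and measures $\rho,\rho'$ on $V(D)$, write
\[ D(\rho,\rho')=\sum_{f\to f'}\rho(f)\rho'(f'). \]
For $\sigma,\delta>0$ with $\delta\le1$, we call $D$ \emph{$(\sigma,\delta,\kappa)$-mixing} if there are families $\mathcal P_1,\dots,\mathcal P_\kappa$ of probability measures on $V(D)$ with the following two properties.
\begin{itemize}
\item[(M1)] Every set of at least $\sigma|V(D)|$ vertices contains the support of a member of one of the families.
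\item[(M2)] If $\rho$ and $\rho'$ belong to the same family, then $D(\rho,\rho')\ge\delta$.
\end{itemize}
A mixing digraph remains so when $\sigma$ is increased. Define the integer $\ell$ by
\[ 2^\ell=2^8q^{d+1}. \]

\begin{proposition}\label{mixing}
The digraph $D_{d,q}$ is $\bigl(2^{10}\ell q^{1-d},\,1/(5q),\,\ell+1\bigr)$-mixing.
\end{proposition}

This is related to the local density lemma of Brada\v{c}, Janzer and Sarkar~\cite{BJS}, who likewise regularize the two projections of a set of flags before using the eigenvalue bound. We need a statement about two different measures, and we prove it from scratch.

\subsection{Spread measures}

For a measure $\rho$ on $F$, let $\rho_X(x)=\sum_y\rho(x,y)$ and $\rho_Y(y)=\sum_x\rho(x,y)$. Put $R=16q^d$. For $0\le i\le\ell$, a probability measure $\rho$ on $F$ is \emph{$i$-spread} if
\begin{equation}\label{spread}
\rho(f)\le\frac1R,\qquad \rho_X(x)\le2^{-i},\qquad \rho_Y(y)\le2^{i-\ell}
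\end{equation}
for every flag $f$, point $x$ and hyperplane $y$. The $\ell+1$ families in Proposition~\ref{mixing} will consist of the $i$-spread measures, one family for each $i$. Since $|F|\ge q^{2d-1}$, the next two lemmas prove the proposition.

\begin{lemma}\label{support}
Every set $Z$ of at least $2^{10}\ell q^d$ flags contains the support of an $i$-spread measure for some $i$.
\end{lemma}

\begin{proof}
For each $0\le i\le\ell$, choose a measure $\rho_i$ of maximum total mass among those which vanish outside $Z$ and satisfy (\ref{spread}). If some $\rho_i$ has mass at least $1$, then its normalization is $i$-spread. Suppose instead that all the masses are less than $1$.

Let $Z_i$, $A_i$ and $B_i$ be the sets of flags, points and hyperplanes at which $\rho_i$ attains equality in (\ref{spread}). Then
\[ |Z_i|<R,\qquad |A_i|<2^i,\qquad |B_i|<2^{\ell-i}. \]
In particular, $A_0$ and $B_\ell$ are empty. By maximality, each $(x,y)\in Z\setminus Z_i$ has $x\in A_i$ or $y\in B_i$.

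Consider a flag $(x,y)\in Z$ which lies in none of the sets $Z_i$. We have $x\in A_\ell$ and $x\notin A_0$. If $i$ is least with $x\in A_i$, then $i\ge1$ and $y\in B_{i-1}$. Now $|A_i||B_{i-1}|<2^{\ell+1}=2^9q^{d+1}$, so by Proposition~\ref{basic} the number of flags in $A_i\times B_{i-1}$ is at most
\[ p|A_i||B_{i-1}|+\lambda\sqrt{|A_i||B_{i-1}|}\le 512q^d+23q^d. \]
Summing over $i$ gives $|Z|\le16(\ell+1)q^d+535\ell q^d<2^{10}\ell q^d$, a contradiction.
\end{proof}

\begin{lemma}\label{arcs}
If $\rho$ and $\rho'$ are both $i$-spread, then $D_{d,q}(\rho,\rho')\ge1/(5q)$.
\end{lemma}

\begin{proof}
The indicator of the arc $(x,y)\to(x',y')$ is
\[ \bigl(p+E(x,y')\bigr)\bigl(1-p-E(x',y)\bigr). \]
Regard $\rho$ and $\rho'$ as matrices with rows indexed by points and columns by hyperplanes, and use the Frobenius inner product and norm. Expanding the product gives
\[ D_{d,q}(\rho,\rho')=p(1-p)+(1-p)\langle\rho_X,E\rho'_Y\rangle-p\langle\rho'_X,E\rho_Y\rangle-\langle\rho,E(\rho')^TE\rangle. \]
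A probability vector with entries at most $a$ has Euclidean norm at most $\sqrt a$. By (\ref{spread}), each of the first two inner products therefore has absolute value at most $\lambda2^{-\ell/2}=1/(16q)$. The third has absolute value at most
\[ \lambda^2\|\rho\|\|\rho'\|\le\frac{\lambda^2}R=\frac1{16q}. \]
Finally, $p(1-p)\ge(q-1)/(q(q+1))\ge1/(3q)$, and $\frac13-\frac18>\frac15$.
\end{proof}

\section{The random subgraph $G_\varphi$}\label{sec:random}

Let $G$ be a graph with a weighting $w$. Number its vertices $1,\dots,n$ so that
\[ w(1)\ge w(2)\ge\dots\ge w(n), \]
and let $\Gamma(v)$ be the set of neighbors $u$ of $v$ with $u<v$. Given a digraph $D$, choose labels $\varphi(1),\dots,\varphi(n)\in V(D)$ independently and uniformly. Let $G_\varphi$ be the spanning subgraph of $G$ whose edges are the pairs $uv$ with $u\in\Gamma(v)$ and $\varphi(u)\to\varphi(v)$.

When $D=D_{d,q}$, the graph $G_\varphi$ is always $K_{d+1}$-free, by Proposition~\ref{basic}(iii). The following theorem controls its independent sets, with no dependence on $n$.

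\begin{theorem}\label{transfer}
Let $D$ be a $(\sigma,\delta,\kappa)$-mixing digraph with $N\ge2$ vertices, where $\sigma\ge1/N$. If
\begin{equation}\label{hyp}
\alpha_w(G)<\frac{\sigma\delta}{32\kappa\log^2 N},
\end{equation}
then $\E\,\alpha_w(G_\varphi)<16\sigma$.
\end{theorem}

We argue by contradiction. For the rest of this section, write $F=V(D)$ and assume that
\begin{equation}\label{theta}
\theta:=\E\,\alpha_w(G_\varphi)\ge16\sigma\ge\frac{16}N.
\end{equation}
We shall construct an independent set of $G$ which is too heavy for (\ref{hyp}).

\subsection{Revealing an independent set}

For each $\varphi$, fix an independent set $I=I(\varphi)$ of $G_\varphi$ of maximum weight. Put
\[ \varepsilon=\frac1{32\log N}\qquad\mbox{and}\qquad L=64\log^2 N. \]
Toss a coin for each vertex, with success probability $\varepsilon$, independently of the other coins and of $\varphi$. Let $T_v=\varphi(v)$ if $v\in I$ and the coin of $v$ succeeds. Otherwise let $T_v=*$, where $*\notin F$. Write $T_{<v}=(T_1,\dots,T_{v-1})$, and define a random measure on $F$ by
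\[ \mu_v(f)=\PP\bigl(v\in I\mbox{ and }\varphi(v)=f\ \big|\ T_{<v}\bigr). \]
The coin of $v$ is independent of $(\varphi,T_{<v})$, so
\begin{equation}\label{intensity}
\PP(T_v=f\mid T_{<v})=\varepsilon\mu_v(f)\qquad\mbox{for every }f\in F.
\end{equation}
Also $\mu_v(F)\le1$, and
\begin{equation}\label{mass}
\E\sum_v w(v)\mu_v(F)=\E\,w(I)=\theta.
\end{equation}

The first lemma says that the measures $\mu_v$ do not concentrate on small sets, because little information has been revealed.

\begin{lemma}\label{entropy}
For each vertex $v$, let $X_v\subseteq F$ be a set determined by $T_{<v}$ with $|X_v|\le\sigma N$. Then
\[ \E\sum_v w(v)\mu_v(X_v)\le\frac\theta4. \]
\end{lemma}

\begin{proof}
Let $\pi$ be a probability measure on $F$, and let $X\subseteq F$ have size at most $\sigma N$. By Jensen's inequality,
\[ \pi(X)+\HH(\pi)-\log N=\sum_{f:\,\pi(f)>0}\pi(f)\log\frac{e^{\mathbf 1_X(f)}}{N\pi(f)}\le\log\bigl(1+(e-1)\sigma\bigr)\le2\sigma. \]
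Apply this to the conditional law of $\varphi(v)$ given $T_{<v}$, and take expectations. With $J_v=\log N-\HH(\varphi(v)\mid T_{<v})$, we obtain
\begin{equation}\label{pointwise}
\E\,\mu_v(X_v)\le\PP(\varphi(v)\in X_v)\le J_v+2\sigma.
\end{equation}

Fix $j\le n$, and put $\Phi=(\varphi(1),\dots,\varphi(j))$ and $T=(T_1,\dots,T_j)$. Entropy is subadditive and does not increase under conditioning, so
\[ \sum_{v\le j}\HH(\varphi(v)\mid T_{<v})\ge\sum_{v\le j}\HH(\varphi(v)\mid T)\ge\HH(\Phi\mid T). \]
The labels are independent and uniform, so $\HH(\Phi)=j\log N$. Consequently
\[ \sum_{v\le j}J_v\le\HH(\Phi)-\HH(\Phi\mid T)\le\HH(T)\le\sum_{v\le j}\HH(T_v). \]
Multiply by $w(j)-w(j+1)\ge0$, where $w(n+1)=0$, and sum over $j$. This gives
\begin{equation}\label{abel}
\sum_v w(v)J_v\le\sum_v w(v)\HH(T_v).
\end{equation}

Put $z_v=\PP(T_v\ne*)$, so that $\sum_v w(v)z_v=\varepsilon\theta$. We have $\HH(T_v)\le g(z_v)$, where $g(z)=z\log(eN/z)$ and $g(0)=0$. As $g$ is concave, the right side of (\ref{abel}) is at most $g(\varepsilon\theta)$. By (\ref{theta}),
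\[ \frac{eN}{\varepsilon\theta}\le2eN^2\log N\le N^4, \]
and hence $g(\varepsilon\theta)\le4\varepsilon\theta\log N=\theta/8$. Since also $2\sigma\le\theta/8$, the lemma follows from (\ref{pointwise}).
\end{proof}

The second lemma uses the independence of $I$. For $f\in F$, let $D^-(f)=\{f'\in F:f'\to f\}$, and define
\[ \Lambda_v(f)=\sum_{u\in\Gamma(v)}\mu_u(D^-(f)),\qquad Y_v=\{f\in F:\Lambda_v(f)>L\}. \]
Both $\Lambda_v$ and $Y_v$ are determined by $T_{<v}$.

\begin{lemma}\label{load}
For every vertex $v$, we have $\E\,\mu_v(Y_v)\le1/N$.
\end{lemma}

\begin{proof}
Fix $v$ and $f$. For $u\in\Gamma(v)$, put $a_u=\varepsilon\mu_u(D^-(f))$, and let
\[ W=\prod_{u\in\Gamma(v)}e^{a_u}\,\mathbf 1[T_u\notin D^-(f)]. \]
The factor indexed by $u$ is determined by $T_1,\dots,T_u$. By (\ref{intensity}), its conditional expectation given $T_{<u}$ is $e^{a_u}(1-a_u)\le1$. Removing the factors one at a time, starting with the last, shows that $\E W\le1$.

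Suppose that $v\in I$ and $\varphi(v)=f$. If some $u\in\Gamma(v)$ had $T_u\in D^-(f)$, then $uv$ would be an edge of $G_\varphi$ inside $I$. So every indicator in $W$ equals $1$, and $W=\exp(\varepsilon\Lambda_v(f))$. By Markov's inequality,
\[ \PP\bigl(v\in I,\ \varphi(v)=f,\ f\in Y_v\bigr)\le\PP(W>e^{\varepsilon L})\le e^{-\varepsilon L}=N^{-2}. \]
Since $Y_v$ is determined by $T_{<v}$, the sum of the left side over $f\in F$ is $\E\,\mu_v(Y_v)$.
\end{proof}

\subsection{Proof of Theorem \ref{transfer}}

Let $\mathcal P_1,\dots,\mathcal P_\kappa$ be families satisfying (M1) and (M2). For each vertex $v$, we decompose the restriction of $\mu_v$ to $F\setminus Y_v$ as follows. While the support of the current measure has at least $\sigma N$ elements, use (M1) to choose a member of one of the families which is supported inside it. Subtract the largest multiple of this member that leaves a non-negative function. Each step shrinks the support, so the process ends. We make all choices by a fixed rule, so that the result is determined by $T_{<v}$.

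Let $X_v$ be the support of the final measure, so $|X_v|<\sigma N$. Let $\nu_{v,i}$ be the sum of the subtracted multiples of members of $\mathcal P_i$. Then $\nu_{v,i}\le\mu_v$, the measure $\nu_{v,i}$ vanishes on $Y_v$, and
\[ \sum_{i=1}^\kappa\nu_{v,i}(F)\ge\mu_v(F)-\mu_v(X_v)-\mu_v(Y_v). \]
By (\ref{theta}), (\ref{mass}) and Lemmas~\ref{entropy} and~\ref{load},
\[ \E\sum_{i=1}^\kappa\sum_v w(v)\nu_{v,i}(F)\ge\theta-\frac\theta4-\frac\theta{16}\ge\frac\theta2. \]
We may therefore fix an outcome of $(T_1,\dots,T_n)$ and an index $i$ such that the numbers $m_v=\nu_{v,i}(F)\in[0,1]$ satisfy
\begin{equation}\label{heavy}
\sum_v w(v)m_v\ge\frac\theta{2\kappa}.
\end{equation}

By (M2) and bilinearity, $D(\nu_{u,i},\nu_{v,i})\ge\delta m_um_v$ for all $u$ and $v$. It follows that
\[ \delta m_v\sum_{u\in\Gamma(v)}m_u\le\sum_{u\in\Gamma(v)}D(\mu_u,\nu_{v,i})=\sum_{f\in F}\nu_{v,i}(f)\Lambda_v(f)\le Lm_v. \]
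Thus
\begin{equation}\label{sparse}
\sum_{u\in\Gamma(v)}m_u\le\frac L\delta\qquad\mbox{whenever }m_v>0.
\end{equation}

Now select each vertex $v$ independently with probability $\delta m_v/(2L)$. Retain a selected vertex $v$ if no member of $\Gamma(v)$ is selected. The retained vertices form an independent set of $G$. By (\ref{sparse}), the vertex $v$ is retained with probability at least $\delta m_v/(4L)$. Taking the expected weight and using (\ref{heavy}) and (\ref{theta}), we find
\[ \alpha_w(G)\ge\frac{\delta\theta}{8\kappa L}\ge\frac{2\sigma\delta}{\kappa L}=\frac{\sigma\delta}{32\kappa\log^2 N}. \]
This contradicts (\ref{hyp}). \hfill$\Box$

\section{Proof of Theorem \ref{main}}\label{sec:main}

Put $d=s-1$ throughout this section.

\subsection{The upper bound}

We use a standard consequence of greedy coloring.

\begin{lemma}\label{greedy}
Let $a\ge2$ and $C>0$. Suppose that, for every $m$, any $m$ vertices of an $n$-vertex graph $H$ include an independent set of size at least $m^{1/a}/C$. Then $\chi(H)\le2Cn^{1-1/a}$.
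\end{lemma}

\begin{proof}
Repeatedly remove a largest independent set, and charge each vertex the reciprocal of the size of the set in which it is removed. The total charge is the number of colors used. The $j$th vertex from the end is removed from a graph with at least $j$ vertices, so its charge is at most $Cj^{-1/a}$. Finally, $\sum_{j\le n}j^{-1/a}\le2n^{1-1/a}$.
\end{proof}

The Erd\H{o}s--Szekeres bound~\cite{ES} states that $r(s,t)\le\binom{s+t-2}{s-1}$, which is at most $t^d$. So any $m$ vertices of a $K_s$-free graph include an independent set of size $\lfloor m^{1/d}\rfloor\ge m^{1/d}/2$. Taking the host $K_{\lceil k\rceil}$ and applying Lemma~\ref{greedy}, we get
\[ h_s(k)\le4\lceil k\rceil^{1-1/d}\le5k^{1-1/d}. \]

\subsection{The lower bound}

Let $\chi_f(G)\ge k\ge4$. By (\ref{dual}), there is a weighting $w$ with $\alpha_w(G)\le1/k$. We show that for any such $w$ there is a spanning $K_s$-free subgraph $H$ with
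\begin{equation}\label{goal}
\alpha_w(H)\le2^{23}\,k^{1/d-1}\log^3 k.
\end{equation}
By (\ref{dual}), this proves the theorem. The uniform weighting gives the statement on independence numbers made in the introduction.

\medskip

{\bf Case 1.} $d\le\log_2k$. Choose a power of two $q$ with $k^{1/d}\le q<2k^{1/d}$, and let $D=D_{d,q}$. Then $2\le q\le k$ and $k\le q^d\le k^2$. Hence $2^\ell\le k^7$, and the number $N$ of flags is at most $k^5$. In particular,
\[ \ell+1\le11\log k\qquad\mbox{and}\qquad\log N\le5\log k. \]
Put
\[ \sigma=\frac{2^{16}q\log^3 k}{k},\qquad\delta=\frac1{5q},\qquad\kappa=\ell+1. \]
As $q^{1-d}\le q/k$, we have $\sigma\ge2^{10}\ell q^{1-d}\ge1/N$. So $D$ is $(\sigma,\delta,\kappa)$-mixing by Proposition~\ref{mixing}. Moreover,
\[ \frac{\sigma\delta}{32\kappa\log^2 N}\ge\frac{2^{16}}{5\cdot32\cdot11\cdot25}\cdot\frac1k>\frac1k\ge\alpha_w(G). \]
By Theorem~\ref{transfer}, some labeling $\varphi$ satisfies
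\begin{equation}\label{caseone}
\alpha_w(G_\varphi)<16\sigma\le2^{21}\,k^{1/d-1}\log^3 k.
\end{equation}
The graph $H=G_\varphi$ is $K_s$-free by Proposition~\ref{basic}(iii), so (\ref{goal}) holds.

\medskip

{\bf Case 2.} $d>\log_2k$. Apply Case 1 with $d'=\lfloor\log_2k\rfloor\ge2$ in place of $d$. The resulting graph is $K_{d'+1}$-free, and hence $K_s$-free. Since $k^{1/d'}\le4\le4k^{1/d}$, the bound (\ref{caseone}) implies (\ref{goal}). \hfill$\Box$

\section{Proof of Theorem \ref{multi}}\label{sec:multi}

Implicit constants in this section may depend on $s_1,\dots,s_b$, and $k$ is large.

For the upper bound, we claim that a union $H_1\cup\dots\cup H_b$ of $K_{s_j}$-free graphs with no independent set of size $t$ has $O(t^{S+1})$ vertices. We use induction on $S$, allowing $s_j=2$, which means that $H_j$ has no edges. The case $S=0$ is immediate. For $s_j\ge3$, the induction hypothesis applies to each neighborhood in $H_j$, with $s_j-1$ in place of $s_j$. The union therefore has maximum degree $O(t^S)$, and the claim follows. Now apply Lemma~\ref{greedy} with $a=S+1$ to subgraphs of $K_{\lceil k\rceil}$.

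\medskip

For the lower bound, we overlay independent copies of the construction, as Alon and R\"odl~\cite{AR} did for multicolor Ramsey numbers. Let $w$ be a weighting of the host $G$ with $\alpha_w(G)\le1/k$. Choose a power of two $q$ with
\[ (k\log^{b-3}k)^{1/(S+1)}\le q<2(k\log^{b-3}k)^{1/(S+1)}. \]
Let $D_j=D_{s_j-1,q}$, with vertex set $F_j$. By Proposition~\ref{mixing}, $D_j$ is $(\sigma_j,1/(5q),\kappa_j)$-mixing, where $\sigma_j=O(q^{2-s_j}\log k)$ and $\kappa_j=O(\log k)$.

Define a digraph $D$ on $F=F_1\times\dots\times F_b$ by joining $(f_1,\dots,f_b)$ to $(f'_1,\dots,f'_b)$ whenever $f_j\to f'_j$ in $D_j$ for at least one $j$. For a labeling $\varphi=(\varphi_1,\dots,\varphi_b)$, we have
\[ G_\varphi=G_{\varphi_1}\cup\dots\cup G_{\varphi_b}, \]
and $G_{\varphi_j}$ is $K_{s_j}$-free.

We claim that $D$ is $(\sigma_0,1/(5q),\kappa)$-mixing, where $\sigma_0=\prod_j\sigma_j$ and $\kappa=\sum_j\kappa_j$. For each pair $(j,i)$, take the family of probability measures on $F$ whose $j$th marginal is $i$-spread. Then (M2) follows from Lemma~\ref{arcs}. If $Z\subseteq F$ has size at least $\sigma_0|F|$, then for some $j$ its projection to $F_j$ has size at least $\sigma_j|F_j|$. By Lemma~\ref{support}, this projection supports a spread measure. Lift that measure to $Z$ by choosing one preimage of each flag. This proves (M1).

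Put $\sigma=Cq(\log k)^3/k$, where $C$ is a sufficiently large constant. The choice of $q$ gives
\[ \sigma_0=O(q^{-S}\log^b k)=O\bigl(q(\log k)^3/k\bigr), \]
so $\sigma\ge\sigma_0\ge1/|F|$. Both $\kappa$ and $\log|F|$ are $O(\log k)$, so (\ref{hyp}) holds as well. By Theorem~\ref{transfer} and (\ref{dual}), some labeling satisfies
\[ \chi_f(G_\varphi)\ge\frac1{16\sigma}=\Omega\Bigl(\frac{k^{S/(S+1)}}{(\log k)^{3+(b-3)/(S+1)}}\Bigr). \]
Since $b\le S$, the exponent of $\log k$ is less than $4$. \hfill$\Box$

\section{Concluding remarks}

$\bullet$ {\bf Logarithmic factors.} We have not determined the power of $\log k$ in $h_s(k)$. The bound $r(s,t)=O(t^{s-1}/\log^{s-2}t)$ of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} improves the upper bound in Theorem~\ref{main} to
\[ h_s(k)=O_s\bigl((k/\log k)^{1-1/(s-1)}\bigr). \]
It is natural to ask whether this is the order of magnitude. In our proof, one logarithm comes from the revealing probability $\varepsilon$, one from the union bound in Lemma~\ref{load}, and one from the number of types of spread measure.

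\bigskip

$\bullet$ {\bf Chromatic number.} Lov\'asz~\cite{Lo} proved that $\chi(G)\le(1+\log n)\chi_f(G)$ for every $n$-vertex graph $G$. So, for $k\ge4$, every $n$-vertex graph with chromatic number at least $k(1+\log n)$ has a $K_s$-free subgraph with chromatic number $\Omega(k^{1-1/(s-1)}/\log^3 k)$. The method says nothing about hosts with large chromatic number and bounded fractional chromatic number.

\bigskip

$\bullet$ {\bf Other forbidden subgraphs.} Theorem~\ref{transfer} applies to any mixing digraph, and so may be useful for other forbidden subgraphs. Property (M2) concerns two different measures, and does not obviously follow from a bound on independent sets. We do not know whether complete graphs are the worst hosts, up to logarithmic factors, for every class of graphs closed under taking subgraphs and blow-ups.

\end{document}
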